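\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{fact}[dfn]{Fact}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{clm}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\Treg}{\Theta_{reg}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{On the derived model at a Woodin limit of Woodin cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in $\mathsf{ZFC}$ that the derived model at a Woodin limit of Woodin cardinals satisfies $\AD_\R+{}$``$\Theta$ is regular.'' No iterability hypothesis is assumed, and the proof uses neither mice nor hod mice. This solves a problem of Gappo and Sargsyan, who reached the same conclusion in self-iterable universes and asked for a coarse construction of a model of this theory from a Woodin limit of Woodin cardinals.
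\end{abstract}

\section{Introduction}

Let $\Treg$ be the theory $\mathsf{ZF}+\AD_\R+{}$``$\Theta$ is regular.'' Its models are the usual starting point for forcing strong combinatorial principles over determinacy. For example, Woodin forced $\mathsf{MM}^{++}(\mathfrak c)$ over such a model \cite{Wo10}.

Woodin obtained $\Treg$ in derived models from hypotheses involving supercompactness; see the accounts in \cite{GS,GMS,MuSa}. Sargsyan later showed, using the theory of hod mice, that a Woodin limit of Woodin cardinals yields some inner model of $\Treg$ \cite{Sar15}. He and Zhu have also announced an exact large cardinal equivalent of the theory \cite{Sar13}. Gappo and Sargsyan \cite{GS} removed the fine structure from one half of Sargsyan's argument. The other half still needed hod mice, and they left open whether a model of $\Treg$ can be obtained from a Woodin limit of Woodin cardinals by coarse methods. We show that the derived model itself is such a model.

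Let $\lambda$ be an inaccessible limit of Woodin cardinals, and let $\Hom_{<\lambda}$ be the pointclass of ${<}\lambda$-universally Baire sets. Let $\R^*$ be the set of reals of a $\Coll(\omega,{<}\lambda)$-generic extension. Suppose that $g\in V(\R^*)$ is $V$-generic for a poset of size ${<}\lambda$. Each $A\in\Hom_{<\lambda}^{V[g]}$ has a canonical extension $A^*\subseteq\R^*$, and we say that $A^*$ is \emph{born in} $V[g]$. The set of all such $A^*$, as $g$ varies, is $\Hom^*$. The \emph{derived model} at $\lambda$ is $L(\Hom^*,\R^*)$.

\begin{thm}[Woodin; see \cite{St09}]\label{dmt}
If $\lambda$ is a limit of Woodin cardinals and of ${<}\lambda$-strong cardinals, then the derived model at $\lambda$ satisfies $\AD^++\AD_\R+{}$``every set of reals is Suslin,'' and its sets of reals are exactly those in $\Hom^*$.
\end{thm}

\begin{thm}[Gappo--Sargsyan \cite{GS}]
If $V$ is self-iterable and $\lambda$ is an inaccessible limit of Woodin cardinals, then the derived model at $\lambda$ satisfies $\Treg$.
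\end{thm}

Our main result replaces self-iterability by a large cardinal property of $\lambda$.

\begin{thm}\label{main}
Let $\lambda$ be a Woodin cardinal which is a limit of Woodin cardinals. Then
\[
L(\Hom^*,\R^*)\models\AD_\R+\text{``$\Theta$ is regular.''}
\]
\end{thm}

\begin{cor}\label{inner}
If $\lambda$ is a Woodin limit of Woodin cardinals, then every ${<}\lambda$-universally Baire set belongs to some $\Gamma\subseteq\Hom_{<\lambda}$ such that $L(\Gamma,\R)\models\Treg$ and $\wp(\R)\cap L(\Gamma,\R)=\Gamma$.
\end{cor}

As far as we know, all earlier proofs that $\Theta$ is regular in the derived model itself assume either supercompactness or some form of iterability. Gappo, M\"uller and Sargsyan \cite{GMS} conjecture that, at a Woodin limit of Woodin cardinals, $\Treg$ holds even in certain Chang-type extensions of the derived model. Theorem \ref{main} is a necessary condition for their conjecture. We do not settle the conjecture itself.

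Here is the plan. Let $M$ be the generic ultrapower by the stationary tower at $\lambda$. A set of reals lying in both $M$ and $V(\R^*)$ belongs to $\Hom^*$ (Lemma \ref{both}). Assuming that $\Theta$ is singular, we will produce such a set which is Wadge above all of $\Hom^*$. Sets of reals are coded by countable sets of measures, and hence by countable sets of ordinals. The main lemma (Lemma \ref{mainlemma}) gives, in $M$, countably many functions on $\Theta$ whose closure points code sets of large Wadge rank. Each of these functions is locally ordinal definable, so an approximation property of the tower (Lemma \ref{approx}) puts it into $V$.

The main lemma is a coarse analogue of Sargsyan's condensing sets (see \cite{LSA}), and the locally definable functions resemble the uB-powerset of \cite{MuSa}. As in \cite{GS}, we enlarge a structure at the bottom and then recover the original determinacy model above it. Lemmas \ref{approx} and \ref{both} adapt Woodin's proofs of presaturation and of the tree production lemma.

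We write $\R=\omega^\omega$ and $j[X]$ for pointwise images. The Wadge rank of $A$ is $w(A)$; a set and its complement have the same rank. If $T$ is a tree on $\omega\times\Ord$, then $T\res y$ is the subtree using only ordinals in $y$. Definitions in $V(\R^*)$ may use a predicate for $V$. By the homogeneity of the collapse, a subset of $V$ that is definable in $V(\R^*)$ from parameters in $V$ belongs to $V$, provided it is a set.

\section{The stationary tower}

Throughout this section $\lambda$ is a Woodin limit of Woodin cardinals. Then $\lambda$ is a limit of ${<}\lambda$-strong cardinals, so Theorem \ref{dmt} applies. The next two facts are standard; see \cite{La04,St09}.

\begin{fact}\label{ub}
$\Hom_{<\lambda}$ is closed under projective definability and is prewellordered by Wadge rank. $\Hom^*$ consists of the sets of reals that are Suslin and co-Suslin in $V(\R^*)$. If $g\in V(\R^*)$ is $V$-generic for a poset of size ${<}\lambda$, then $V(\R^*)$ is also a symmetric extension of $V[g]$ at $\lambda$, and for $A\in\Hom^{V[g]}_{<\lambda}$,
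\[
(\mathrm{HC}^{V[g]},\in,A)\prec(\mathrm{HC}^{V(\R^*)},\in,A^*).
\]
\end{fact}

\begin{fact}\label{tower}
Let $G$ be $V$-generic for the countable stationary tower $\Q_{<\lambda}$, and let $j\colon V\to M$ be the generic ultrapower.
\begin{enumerate}
\item $M$ is wellfounded and closed under $\omega$-sequences in $V[G]$, and $j(\omega_1)=\lambda=\omega_1^{V[G]}$. A condition $a$ is in $G$ if and only if $j[\bigcup a]\in j(a)$.
\item (Presaturation) Every countable subset of $V$ in $V[G]$ is contained in a set of $V$ of $V$-cardinality ${<}\lambda$.
\item For cofinally many Woodin $\delta<\lambda$, $G_\delta=G\cap\Q_{<\delta}$ is $V$-generic, and $M$ is the direct limit of the corresponding ultrapowers $j_\delta\colon V\to M_\delta$. The set $\R^*=\R^{V[G]}=\R^M$ is the set of reals of a $\Coll(\omega,{<}\lambda)$-generic extension of $V$.
\item $j(A)=A^*$ for $A\in\Hom_{<\lambda}$, and $\Hom^*$ is a Wadge initial segment of $j(\Hom_{<\lambda})$, possibly all of it. In particular $\Hom^*\in M$.
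\end{enumerate}
\end{fact}

Clause (4) is part of the proof of the derived model theorem in \cite{St09}. Briefly, the measures of a sufficiently complete homogeneity system for $A\in V[G_\delta]$ come from $V$, and their images under $j$ form a homogeneity system for $A^*$ in $M$.

By (2), every $\omega$-sequence of elements of $V$ that lies in $V[G]$ lies in $V(\R^*)$. Consequently $\Hom^*$ is closed under countable joins in $V[G]$. For the rest of this section we fix $G$, $j$ and $M$ as above.

\begin{lem}\label{approx}
If $b\subseteq\lambda$ is in $V[G]$ and $b\cap\alpha\in V$ for all $\alpha<\lambda$, then $b\in V$.
\end{lem}
\begin{proof}
Suppose that $p$ forces $\dot b$ to be a counterexample. Let $P$ be the set of triples $(a,\alpha,s)$ such that $a\in\Q_{<\lambda}$, $s\subseteq\alpha<\lambda$, and $a$ forces ``if $p\in\dot G$ then $\dot b\cap\alpha\neq s$.'' Since $\lambda$ is Woodin, there is $\kappa<\lambda$ with $p\in V_\kappa$ and the following property. For every limit $\beta\in(\kappa,\lambda)$ there is $i\colon V\to N$ with critical point $\kappa$ such that
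\[
i(\kappa)>\beta,\qquad V_{\beta+1}\subseteq N,\qquad i(P\cap V_\kappa)\cap V_\beta=P\cap V_\beta.
\]
For $t\subseteq\kappa$ let $D_t=\{a\in V_\kappa\mid\exists\alpha<\kappa\ (a,\alpha,t\cap\alpha)\in P\}$. Say that $X$ \emph{captures} $D_t$ if $X\cap\bigcup a\in a$ for some $a\in X\cap D_t$. Say that $X'\supseteq X$ \emph{end-extends} $X$ if $X'\cap V_\gamma=X\cap V_\gamma$ for all $\gamma\in X\cap\kappa$. Fix a large regular $\Omega$.

We first show that, for each $t$, club many countable $X\prec V_{\kappa+1}$ have a countable end-extension $X'\prec V_{\kappa+1}$ capturing $D_t$. Otherwise the counterexamples form a condition $a_0$. Either $a_0$ has an extension incompatible with $p$, or it has two extensions that decide some statement ``$\alpha\in\dot b$'' differently. Take $\beta$ so large that these objects lie in $V_\beta$, and take $i$ as above. Whatever $i(t)$ is, one of these extensions, say $a$, belongs to $i(D_t)$.

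Choose a countable $X_1\prec H_\Omega$ with $X_1\cap\bigcup a\in a$ which contains $a$, $i\res V_{\kappa+1}$, $i(V_{\kappa+1})$ and a wellorder of $i(V_{\kappa+1})$ belonging to $N$. Then $X=X_1\cap V_{\kappa+1}\in a_0$, so $i[X]=i(X)\in i(a_0)$. In $N$, let $X'$ be the Skolem hull of $i(X)\cup(X_1\cap\bigcup a)\cup\{a\}$ in $i(V_{\kappa+1})$. Since $X'\subseteq X_1$, it end-extends $i(X)$ and captures $i(D_t)$. This contradicts $i(X)\in i(a_0)$.

Now let $q$ be the set of countable $X\prec V_{\kappa+1}$ such that $X\cap\bigcup p\in p$ and $X$ captures $D_t$ for every $t\in X\cap\wp(\kappa)$. We check that $q$ is stationary. Given a function on $V_{\kappa+1}^{<\omega}$, take a countable $X_0\prec H_\Omega$ containing it and $p,\kappa,P$, with $X_0\cap\bigcup p\in p$. Given $X_n$ and $t\in X_n\cap\wp(\kappa)$, take an end-extension $X'$ of $X_n\cap V_{\kappa+1}$ capturing $D_t$, and let
\[
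X_{n+1}=\{F(v)\mid F\in X_n\text{ is a function on }V_\kappa,\ v\in X'\cap V_\kappa\}.
\]
Then $X_n\prec X_{n+1}\prec H_\Omega$ and $X_{n+1}\cap V_\kappa=X'\cap V_\kappa$. With suitable bookkeeping, $\bigcup_nX_n\cap V_{\kappa+1}$ is in $q$ and is closed under the given function.

If a generic filter contains $q$, then it contains $p$ and, by Fact \ref{tower}(1), meets $D_t$ for every $t\subseteq\kappa$ in $V$. Thus $q$ forces $\dot b\cap\kappa\notin V$, a contradiction.
\end{proof}

\begin{lem}\label{both}
If $B\subseteq\R^*$ and $B\in M\cap V(\R^*)$, then $B\in\Hom^*$.
\end{lem}
\begin{proof}
It is enough to show that every such $B$ is Suslin in $V(\R^*)$. Write $B=\{x\mid V(\R^*)\models\varphi(x,r,v)\}$ with $r\in\R^*$ and $v\in V$. Choose $\beta<\lambda$ and functions $Y\mapsto B_Y\subseteq\R$ and $Y\mapsto r_Y\in\R$ on $\wp_{\omega_1}(V_\beta)$ representing $B$ and $r$. Increasing $\beta$, choose $a\subseteq\wp_{\omega_1}(V_\beta)$ in $G$ forcing that the objects represented by these functions are related by $\varphi$ and $v$ in this way.

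For $\alpha\in(\beta,\lambda)$ let $\sigma_\alpha$ be the set of triples $(p,\dot r,\dot x)$ such that $\dot r,\dot x$ are nice $\Coll(\omega,\alpha)$-names for reals and $p$ forces that $\varphi(\dot x,\dot r,v)$ holds in the symmetric extension at $\lambda$. A countable $X\prec(V_{\alpha+\omega},\in,\sigma_\alpha)$ \emph{certifies} $(r',x)$ if there are a filter $g\subseteq X\cap\Coll(\omega,\alpha)$ meeting all dense sets in $X$ and a triple $(p,\dot r,\dot x)\in X\cap\sigma_\alpha$ with $p\in g$, $\dot r^g=r'$ and $\dot x^g=x$.

There is a function $F_\alpha$ such that, whenever $X$ is closed under $F_\alpha$, $Y=X\cap V_\beta\in a$, and $X$ certifies $(r_Y,x)$, we have $x\in B_Y$. For otherwise the counterexamples $X$ form a condition below $a$. Force below it, obtaining $j'$ and represented objects $r',B'$. Then $j'[V_{\alpha+\omega}]$ certifies $(r',x)$ for some $x\notin B'$. The certifying filter pulls back to a $V$-generic filter, so $\varphi(x,r',v)$ holds in the corresponding symmetric extension. This contradicts the choice of $a$.

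For an enumeration $e$ of some $Y\in a$, let $S_\alpha(e)$ be the tree of attempts to build a real $x$, a model $X$ closed under $F_\alpha$ with $X\cap V_\beta=Y$, and a certificate for $(r_Y,x)$ over $X$. Then $p[S_\alpha(e)]\subseteq B_Y$. Fix $\delta>\beta$ as in Fact \ref{tower}(3) and an enumeration $e\in M_\delta$ of $j_\delta[V_\beta]$. Let $S'_\alpha=j_\delta(S_\alpha)(e)$. The sequence $\langle S'_\alpha\mid\beta<\alpha<\lambda\rangle$ is in $V[G_\delta]\subseteq V(\R^*)$.

Applying the factor map $M_\delta\to M$ to branches shows that $p[S'_\alpha]\subseteq B$. Conversely, let $x\in B$. Choose $\alpha$ and a $V$-generic $g\subseteq\Coll(\omega,\alpha)$ in $V(\R^*)$ with $x,r\in V[g]$. The set $X=j_\delta[V_{\alpha+\omega}]$ is countable in $V(\R^*)$, is closed under $j_\delta(F_\alpha)$, meets $j_\delta(V_\beta)$ in $j_\delta[V_\beta]$, and certifies $(r,x)$ by means of $j_\delta[g]$. So $x\in p[S'_\alpha]$. Hence $B=\bigcup_\alpha p[S'_\alpha]$ is Suslin in $V(\R^*)$.
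\end{proof}

\section{Towers of measures}

A pointclass $\Gamma$ is \emph{good} if it is closed under countable joins, $\wp(\R)\cap L(\Gamma,\R)=\Gamma$, and
\[
L(\Gamma,\R)\models\AD^++\AD_\R+\mathsf{DC}+\text{``every set of reals is Suslin.''}
\]
In the situation of Fact \ref{tower}, $\Hom^*$ is good in $M$. Here $\mathsf{DC}$ follows from $\mathrm{cf}(\Theta)>\omega$ by \cite{Sol}.

In this section we work in $D=L(\Gamma,\R)$ for a good $\Gamma$, and write $\theta=\Theta^D$. Note that $D$ contains every $\omega$-sequence from $\theta$. A \emph{measure} is a countably complete ultrafilter on some $\theta^n$ which concentrates on $\gamma^n$ for some $\gamma<\theta$.

\begin{fact}\label{ad}
The following hold in $D$.
\begin{enumerate}
\item (Martin; see \cite{MS}) Every set of reals is homogeneously Suslin.
\item (Kunen; see \cite[28.21]{Kan}) Every measure is OD, and there is an OD enumeration $\langle\nu_\alpha\mid\alpha<\theta\rangle$ of all measures.
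\item (Solovay \cite{Sol}) The sets $\{a\in\wp_{\omega_1}(\R)\mid a\text{ is closed under }F\}$, for $F\colon\R^{<\omega}\to\R$, generate a countably complete ultrafilter.
\item (Woodin; see \cite[Theorem 3.4]{CK}) Let $Z$ be a countable set of ordinals, and let $E\subseteq Z^\omega$ be OD from a set of ordinals $S$ and $Z$. There are a set of ordinals $S'$, OD from $S$ and $Z$, and a formula $\psi$ such that for $v\in Z^\omega$, $v\in E$ if and only if $L[S',v]\models\psi(S',v)$.
\item (Moschovakis \cite[6C.3, 6E.1]{Mos}) Let $Z$ be a countable set of ordinals. If $S$ is a tree projecting to $P\subseteq Z^\omega\times\R^{m+1}$, then $\forall^{\R}P$ is the projection of a tree OD from $S$ and $Z$. If $S$ projects to $P\subseteq Z^\omega$, and player II has a strategy in the game on $Z$ ensuring that the play is in $P$, then she has one that is OD from $S$ and $Z$.
\end{enumerate}
\end{fact}

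A few comments are in order. The length of the enumeration in (2) comes from the Coding Lemma and the fact that, under $\AD_\R$, the sets of reals OD from a given one are Wadge bounded. Clauses (4) and (5) are usually stated for $Z=\omega$. For (4), apply that case to the set of reals coding the order type of $Z$ and an element of $E$, and evaluate the resulting $\infty$-Borel code in a collapse of $L[S',v]$. Clause (5) consists of the second and third periodicity theorems, applied to the scale given by the leftmost branches of $S$. Their proofs use only the wellorder of $Z$ and the determinacy of games on $Z$.

If $\pi\colon\R\to X$ is onto, the image of the ultrafilter in (3) under $a\mapsto(\pi[a],a)$ does not depend on $\pi$, by uniformization. It is therefore OD from $X$. The phrase \emph{almost all} $(\rho,a)\in\wp_{\omega_1}(X)\times\wp_{\omega_1}(\R)$ refers to this image. Ultrapowers of the ordinals by it are wellfounded, by $\mathsf{DC}$.

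Let $W$ be the set of $t\in\theta^\omega$ such that $\langle\nu_{t(n)}\mid n<\omega\rangle$ is a countably complete tower. That is, $\nu_{t(n)}$ is a measure on $\theta^n$, the measures project to one another, and whenever $A_n\in\nu_{t(n)}$ for all $n$, there is $u$ with $u\res n\in A_n$ for all $n$. For $e\in\theta^\omega$ let
\[
W_e=\{z\in\R\mid e\circ z\in W\}.
\]
A \emph{code over} $Z\subseteq\theta$ is a pair $d=(e,z)$, where $e\in Z^\omega$ and $z$ is a real coding a continuous function. Let $B_d$ be the preimage of $W_e$ under this function. By Fact \ref{ad}(1), every set of reals is $B_d$ for some code $d$.

Let $Z\subseteq\theta$ be countable, and let $\vec P$ be a finite list of relations on finite sequences of integers and elements of $Z$. We write $\fA(Z)$ for the structure with sorts $\omega$, $\R$, $Z$ and $Z^\omega$, equipped with arithmetic, evaluation of sequences, the relations $\vec P$, and $W\cap Z^\omega$. For nonempty $y\subseteq Z$, $\fA(y)$ is the restriction to $y$. If $e$ enumerates $y$, a sentence about $\fA(y)$ amounts to a projective statement about $W_e$ and a real coding the relations.

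\begin{lem}\label{skolem}
Let $Z\subseteq\theta$ be countable.
\begin{enumerate}
\item $Z^\omega\cap W$ and $Z^\omega\setminus W$ are projections of trees OD from $Z$.
\item If $\fA(Z)\models\chi$, then there is $F\colon Z^{<\omega}\to Z$, OD from $Z$ and $\vec P$, such that $\fA(y)\models\chi$ for every $y\subseteq Z$ closed under $F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\gamma<\theta$ be least such that the measures $\nu_\alpha$, $\alpha\in Z$, concentrate on $\gamma^{<\omega}$. A tower fails to be countably complete if and only if the direct limit of its ultrapowers of the ordinals is illfounded. So the Martin--Solovay tree of descending sequences gives a tree for $Z^\omega\setminus W$.

For a countable $\rho\subseteq\wp(\gamma^{<\omega})$, let $S^\rho$ be the tree of attempts to build a tower $t\in Z^\omega$ and $u\in\gamma^\omega$ such that $u\res n\in A$ whenever $A\in\rho\cap\nu_{t(n)}$. Let $S$ be the ultraproduct of the trees $S^\rho$ over almost all $\rho$. If $t\in W$, then every $S^\rho_t$ has a branch, and the leftmost branches give a branch of $S_t$. If $t\notin W$, then $S^\rho_t$ is wellfounded for almost all $\rho$, so $S_t$ is wellfounded by countable completeness. Thus $p[S]=Z^\omega\cap W$.

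(2) Let $E=\{e\in Z^\omega\mid\fA(\mathrm{ran}(e))\models\chi\}$. Write the elements of $\mathrm{ran}(e)^\omega$ as $e\circ z$. By (1), atomic formulas and their negations then define projections of trees that are OD from $Z$ and $\vec P$. Such projections are closed under finite unions, finite intersections and $\exists^\R$, and under $\forall^\R$ by Fact \ref{ad}(5). So $E$ is such a projection.

Player II can ensure that a play of the game on $Z$ is in $E$, simply by enumerating $Z$. By Fact \ref{ad}(5) she has a winning strategy $F$ which is OD from $Z$ and $\vec P$. If $y$ is closed under $F$, let player I enumerate $y$ against $F$. The resulting play is in $E$ and has range $y$.
\end{proof}

\section{Proof of the main theorem}

Let $\Gamma$ be good, and suppose that $\theta$ is singular in $D=L(\Gamma,\R)$. Fix a finite fragment $\mathsf{ZF}_0$ of $\mathsf{ZF}$ which suffices for the basic theory of Wadge ranks and of the hierarchy $L_\eta(\wp(\R))$. In particular, a transitive model of $\mathsf{ZF}_0+V=L(\wp(\R))$ is a level of the hierarchy built over its own sets of reals, and it is the image of its $\Ord\times\wp(\R)$ under a definable map. Let $\fM$ be the least level $L_\eta(\Gamma,\R)$ satisfying $\mathsf{ZF}_0+{}$``$\Theta$ is singular.''

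\begin{dfn}
A \emph{witness} is a triple $(c,f,T)$ such that
\begin{enumerate}
\item $c$ is a code, and $f$ and $T$ are definable over $\fM$ from $B_c$;
\item $f\colon\R\to\theta$ is cofinal, and $T$ is a tree on $\omega\times\theta$ with $p[T]=\R$;
\item for each $\xi<\theta$, $f$ is bounded on $\{x\mid\exists u\,((x,u)\in[T]\wedge u(0)=\xi)\}$.
\end{enumerate}
\end{dfn}

A witness exists. To see this, take $\mu<\theta$ and an increasing cofinal $f_0\colon\mu\to\theta$ in $\fM$. Take a regular scale on a set $P$ that is not $\mu$-Suslin. One of its norms, say the first norm $\phi_0$, attains every value below $\mu$. Put $|x|=\phi_0(x)$ if $x\in P$ and $\phi_0(x)<\mu$, and $|x|=0$ otherwise. Let $f(x)=f_0(|x|)$. Let $T$ be the union of two trees: the part of the tree of the scale with first ordinal below $\mu$, and a tree with first ordinal $0$ projecting to $\{x\mid|x|=0\}$. Every branch $(x,u)$ of $T$ satisfies $|x|\le u(0)<\mu$, so (2) and (3) hold. Minimizing the ordinal parameter in the definition of such a pair $(f,T)$ gives (1).

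\begin{dfn}
A function $h\colon\theta^n\to\theta$ in $V$ is \emph{$c$-canonical} if, for club many $X\in\wp_{\omega_1}(\theta)$, the function $h\res X^n$ is OD in $D$ from $X$ and $c$.
\end{dfn}

\begin{dfn}
Let $\lambda$ be a Woodin limit of Woodin cardinals. A good pointclass $\Gamma$ is \emph{$\lambda$-stable} if either
\begin{enumerate}
\item $\Gamma$ is a proper Wadge initial segment of $\Hom_{<\lambda}$, or
\item $\Gamma=\Hom_{<\lambda}$, and $\Q_{<\lambda}$ forces that the generic embedding sends $\Gamma$ to $\Hom^*$.
\end{enumerate}
\end{dfn}

The following is our main lemma.

\begin{lem}\label{mainlemma}
Let $\lambda$ be a Woodin limit of Woodin cardinals, let $\Gamma$ be $\lambda$-stable, and let $(c,f,T)$ be a witness for $\Gamma$. Then there is a countable set $\cG$ of $c$-canonical functions with the following property. If $y\subseteq\theta$ is countable and closed under $\cG$, $e$ enumerates $y$, and $x\in p[T\res y]$, then $f(x)<w(W_e)$.
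\end{lem}
\begin{proof}
Let $G\subseteq\Q_{<\lambda}$ be generic, with ultrapower $k\colon V\to N$. We write $\Gamma^*$, $D^*$, $\theta^*$, $\fM^*$, $W^*$, $c^*$, $f^*$, $T^*$ for the images under $k$. We prove the conclusion in $N$ for these objects. This suffices by elementarity.

By stability and Fact \ref{tower}(4), $\Gamma^*$ is a Wadge initial segment of $\Hom^*$. It is definable in $V(\R^*)$ from a parameter in $V$, by a definition not depending on $G$. In the first case of stability, it consists of the sets of rank below $w(B^*)$, where $B\in\Hom_{<\lambda}$ has least rank outside $\Gamma$. The map $\iota=k\res\theta$ sends $w(A)$ to $w(A^*)$. By homogeneity, $\iota$ belongs to $V$ and is independent of $G$. The same is therefore true of $c^*$ and of
\[
Z_0=\iota[\theta].
\]
Also $U=W^*\cap V$ belongs to $V$. For $e\in(\theta^*)^\omega\cap V$, put $U_e=\{z\in\R^V\mid e\circ z\in U\}$.

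\begin{clm}\label{c1}\leavevmode
\begin{enumerate}
\item[(a)] If $e\in(\theta^*)^\omega\cap V$, then $U_e\in\Gamma$ and $(U_e)^*=W^*_e$.
\item[(b)] If $t\in(\theta^*)^\omega\cap N$, then $t\in W^*\iff k\circ t\in k(U)$.
\item[(c)] If $t\in(\theta^*)^\omega\cap N$, then $t\in W^*\iff k(\iota)\circ t\in k(U)$.
\end{enumerate}
\end{clm}

For (a), Lemma \ref{skolem}(1) gives trees for $W^*_e$ and its complement that are OD from $e$ in $D^*$. These trees are in $V$, so $U_e\in\Hom_{<\lambda}$ and $(U_e)^*=W^*_e$. Thus $k(U_e)\in k(\Gamma)$, and hence $U_e\in\Gamma$.

For (b), cover the range of $t$ by a set $Z\subseteq\theta^*$ in $V$ which is countable in $V[G]$. The two trees of Lemma \ref{skolem}(1) for $Z$ are in $V$, where they project to $Z^\omega\cap U$ and $Z^\omega\setminus U$. One of them has a branch over $t$, and $k$ maps this branch pointwise to a branch over $k\circ t$ of the image tree.

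For (c), note that for $t\in\theta^\omega$ in $V$ we have $k(t)=\iota\circ t$. So $t\in W$ if and only if $\iota\circ t\in U$. Now apply $k$. This proves the claim.

\medskip
Next we add parameters which exhaust $\theta^*$ and $\R^*$, but which define no new subsets of $Z_0^{<\omega}$.

\begin{clm}\label{c2}
In $V[G]$ there are increasing sequences $\langle Z_i\mid 1\le i<\lambda\rangle$ and $\langle R_i\mid1\le i<\lambda\rangle$ of countable sets, with $Z_0\subseteq Z_1$, $\bigcup_iZ_i=\theta^*$ and $\bigcup_iR_i=\R^*$, having the following properties. Let $\cS$ be the collection of all sets of finite sequences of ordinals that are OD in $D^*$ from $c^*$, $Z_0$ and finitely many pairs $(Z_i,R_i)$. Then
\begin{enumerate}
\item[(a)] $\cS\subseteq V$;
\item[(b)] every subset of $Z_0^{<\omega}$ in $\cS$ is OD in $D^*$ from $c^*$ and $Z_0$.
\end{enumerate}
\end{clm}

In $V[G]$, enumerate $\theta^*$ and $\R^*$ in order type $\lambda=\omega_1$. At stage $i\ge1$, choose $\gamma_i<\theta^*$ above the $i$th ordinal and above all earlier $Z_l$. Choose $B\in\Gamma^*$ with $w(B)\ge\gamma_i$. Define a surjection $\pi\colon\R^*\to\gamma_i$ by letting $\pi(z)$ be the rank of the preimage of $B$ under the continuous function coded by $z$, or $0$ if this rank is not below $\gamma_i$.

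Consider pairs $(s,p)$, where $s\in V$ is a subset of $Z_0^{<\omega}$, $p$ consists of $c^*$, $Z_0$ and finitely many earlier pairs $(Z_l,R_l)$, and $s$ is not OD from $p$ in $D^*$. There are countably many such pairs in $V[G]$. For each of them, in $D^*$, $s$ is not OD from $p,\rho,a$ for almost all $(\rho,a)\in\wp_{\omega_1}(\gamma_i)\times\wp_{\omega_1}(\R^*)$. For otherwise, send $(\rho,a)$ to the position of $s$ in the canonical wellorder of the sets OD from $p,\rho,a$. This function represents an ordinal in the ultrapower, and $s$ is definable from that ordinal, $\gamma_i$ and $p$. So we may fix $F_{s,p}\colon(\R^*)^{<\omega}\to\R^*$ in $D^*$ such that $s$ is not OD from $p,\pi[a],a$ whenever $a$ is countable and closed under $F_{s,p}$.

Choose a $V$-cardinal $\alpha_i<\lambda$ above the earlier ones and a $V$-generic $g_i\subseteq\Coll(\omega,\alpha_i)$ in $V(\R^*)$ such that:
\begin{itemize}
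\item $V[g_i]$ contains the earlier $g_l$ and the $i$th real;
\item $B$ and all the $F_{s,p}$ are born in $V[g_i]$;
\item the $i$th ordinal and all members of the earlier $Z_l$ are ranks of sets born in $V[g_i]$.
\end{itemize}
This is possible because only countably many demands are made. Let $R_i=\R^{V[g_i]}$, and let $Z_i$ be the set of ranks below $\gamma_i$ of sets born in $V[g_i]$. By Fact \ref{ub}, $R_i$ is closed under every $F_{s,p}$, and $Z_i=\pi[R_i]$.

The set $Z_i$ is definable in $V(\R^*)$ from $R_i$ and $\gamma_i$. Given $i_1<\dots<i_n$, the factor lemma for the collapse presents $V[g_{i_1}]\subseteq\dots\subseteq V[g_{i_n}]\subseteq V(\R^*)$ as arising from a generic for
\[
\Coll(\omega,\alpha_{i_1})\times\dots\times\Coll(\omega,\alpha_{i_n})\times\Coll(\omega,{<}\lambda).
\]
Coordinatewise automorphisms fix the names for $R_{i_1},\dots,R_{i_n}$ and $\R^*$. This gives (a). For (b), let $s\in\cS$ be a subset of $Z_0^{<\omega}$. By (a), $s\in V$. By the choice of the functions $F_{s,p}$, the last pair $(Z_i,R_i)$ can be dropped from any definition of $s$. Repeating this proves (b) and the claim.

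\medskip
We identify functions with their graphs. Let $\cH$ be the set of all $h\colon\theta^n\to\theta$ in $V$, for $n<\omega$, whose copy on $Z_0$ under $\iota$ is OD in $D^*$ from $c^*$ and $Z_0$. By homogeneity, $\cH$ is in $V$ and is independent of $G$. The copy of $h$ is $k(h)\res k[\theta]^n$. So, for $h\in\cH$, every generic filter contains the set of $X\in\wp_{\omega_1}(\theta)$ such that $h\res X^n$ is OD in $D$ from $X$ and $c$. Hence this set contains a club, and $h$ is $c$-canonical. Since $|\cH|<\lambda$ in $V$, the set
\[
\cG=k[\cH]
\]
is in $N$, and is there a countable set of $c^*$-canonical functions. We show that it is as required.

Fix a countable $y\subseteq\theta^*$ closed under $\cG$. Let
\[
Y=\{k(F)(s)\mid n<\omega,\ F\in\cS,\ F\colon Z_0^n\to\theta^*,\ s\in(k(\iota)[y])^n\},
\qquad Z_i^y=Y\cap k(Z_i).
\]
To obtain the members of $Z^y_i$, it is enough to use functions $F$ into $Z_i$. There are fewer than $\lambda$ of these in $V$, so $Z_i^y$ is countable and belongs to $N$. Constant functions show that $k[Z_i]\subseteq Z_i^y$. Composition shows that $Z_i^y$ is closed under $k(F)$ for every $F\colon Z_i^{<\omega}\to Z_i$ in $\cS$. Finally, Claim \ref{c2}(b) and the closure of $y$ under $\cG$ give
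\begin{equation}\label{bottom}
Z_0^y=k(\iota)[y].
\end{equation}

Given relations $\vec P$ from $\cS$, let $\fA_i$ be the structure $\fA(Z_i)$ of $D^*$. Let $\fA_i^y$ be the analogous structure of $N$ on $Z_i^y$, with the relations $k(\vec P)$ and with $k(U)$ in place of $W$.

\begin{clm}\label{c3}
$\fA_i$ and $\fA_i^y$ satisfy the same sentences.
\end{clm}

Suppose that $\fA_i\models\chi$, and take $F$ from Lemma \ref{skolem}(2) in $D^*$. Then $F\in\cS\subseteq V$. By Claim \ref{c1}(a) and the projective absoluteness in Fact \ref{ub}, the following holds in $V$: for each countable $y'\subseteq Z_i$ closed under $F$, the structure on $y'$ given by $\vec P$ and $U$ satisfies $\chi$. Apply $k$ and take $y'=Z_i^y$. This proves the claim.

\medskip
Consider the language of set theory with a constant for each real and for each code over $Z_i$, where the code $d$ denotes $B_d$. Let $\Th_i$ be the theory of $\fM^*$ in this language. We regard it as a subset of $Z_i^\omega\times\R^*$. It is OD from $Z_i$ in $D^*$.

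\begin{clm}\label{c4}
For some $m\ge i$ and some relations from $\cS$, $\Th_i$ is definable in $\fA_m$.
\end{clm}

Work in $D^*$. Call a pair $(e,d)$ \emph{correct} if $e$ enumerates $Z_i$ and
\[
B_d=\{\langle z,x\rangle\mid(e\circ z,x)\in\Th_i\}.
\]
Choose $l\ge i$ such that $\omega\subseteq Z_l$ and some correct pair has its code over $Z_l$. Regard such pairs as elements of $Z_l^\omega$. By Fact \ref{ad}(4), the correctness of $v\in Z_l^\omega$ is expressed in $L[S',v]$ by a fixed formula, where $S'$ is OD from $Z_i$ and $Z_l$.

Reals code elements of $Z_l^\omega$ through wellorders of $\omega$ of the order type of $Z_l$. Choose $n$ such that the countable set $E$ of elements of $Z_l^\omega$ coded by reals in $R_n$ contains a correct pair. Let $K$ be $\mathrm{HOD}$ relative to the parameters $Z_i,Z_l,R_n$. Let $\mathbb B\in K$ be the Vop\v enka algebra of nonempty subsets of $E$ that are OD from these parameters. By Vop\v enka's theorem, there is a name $\dot v\in K$ such that every member of $E$ is the value of $\dot v$ under some $K$-generic filter. Since $S'\in K$, some $q\in\mathbb B$ forces the formula expressing that $\dot v$ is correct. So every $K$-generic filter in $D^*$ containing $q$ yields a correct pair.

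Under $\AD$, a wellorderable family of subsets of a countable set is countable. Thus $\mathbb B$ and $\wp(\mathbb B)\cap K$ are countable in $D^*$. In particular, $K$-generic filters containing $q$ exist. Moreover, for large $m$, relations on $Z_m$ belonging to $\cS$ code the order of $\mathbb B$, the condition $q$, the name $\dot v$, and a list of all dense subsets of $\mathbb B$ in $K$. Now $(t,x)\in\Th_i$ if and only if there is a filter containing $q$ and meeting the listed dense sets whose value $(e,d)$ of $\dot v$ satisfies
\[
\exists z\,(t=e\circ z\wedge\langle z,x\rangle\in B_d).
\]
This is a definition over $\fA_m$, and the claim is proved.

\medskip
Fix such a definition for each $i$, and let $\Th_i^y$ be the set it defines in $\fA_m^y$. We regard $\Th_i^y$ as a set of sentences with constants for the reals and for the codes over $Z_i^y$. Apply Claim \ref{c3} at a sufficiently large index, with the relevant sets $Z_m$ among the relations. We obtain the following principle.

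\begin{quote}
$(*)$ Any true sentence about some $\fA_m$ and finitely many of the $\Th_i$ is also true about $\fA_m^y$ and the corresponding $\Th_i^y$.
\end{quote}

For a code $d=(e,z)$ over $Z_i^y$, let $B_d^y$ be the preimage of $k(U)_e$ under the function coded by $z$. Applying $k$ to Claim \ref{c1}(a) gives $B_d^y\in\Gamma^*$. Conversely, every set in $\Gamma^*$ has a code $(e,z)$ over some $Z_i$, and by Claim \ref{c1}(b) it equals $B^y_{(k\circ e,z)}$. So the sets $B_d^y$ are exactly the members of $\Gamma^*$.

The code $c^*$ is given by relations in $\cS$, and its counterpart in $\fA_0^y$ is $k(c^*)$. By Claim \ref{c1}(c), $B^y_{k(c^*)}=B_{c^*}$. We write $\dot f$ for the definition of $f$ from the constant $c^*$ in $\Th_i$, and from the constant $k(c^*)$ in $\Th_i^y$.

\begin{clm}\label{c5}
$\Th_i^y$ is the theory of $\fM^*$ when each code $d$ over $Z_i^y$ is interpreted as $B_d^y$.
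\end{clm}

By $(*)$, the sets $\Th_i^y$ cohere. Their union $\Th^y$ is a complete consistent theory containing the parameter-free theory of $\fM^*$. By a \emph{term} we mean a description ``the unique $v$ such that $\psi(v)$,'' where $\psi$ may contain constants and the theory asserts existence and uniqueness. Again by $(*)$:
\begin{itemize}
\item $\Th^y$ assigns the real constants their true values, and contains ``$x\in d$'' if and only if $x\in B_d^y$;
\item if $\Th^y$ says that a term is a real, then it says that the term equals some real constant;
\item there is no sequence of terms $\tau_n$ such that ``$\tau_{n+1}\in\tau_n$'' is in one fixed $\Th_i^y$ for all $n$.
\end{itemize}

We show that $\Th^y$ has witnesses for sets of reals. Suppose that ``$\exists B\subseteq\R\,\varphi(B)$'' is in $\Th_i^y$. Let $\psi(x)$ be the formula
\[
\exists B\subseteq\R\,(\varphi(B)\wedge w(B)<\dot f(x)).
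\]
Since $f^*$ is cofinal, for any choice of the constants in $\varphi$, if $\Th_i$ contains ``$\exists B\,\varphi(B)$'' then it contains $\psi(x)$ for some real $x$. By $(*)$, there is $x\in\R^*$ with $\psi(x)\in\Th_i^y$.

Choose $l\ge i$ with $x\in p[T^*\res Z_l]$. Note that $T^*\res Z_l\in\cS$. Since $Z_l$ is countable and $\mathrm{cf}(\theta^*)>\omega$, clause (3) in the definition of a witness shows that $f^*$ is bounded on $p[T^*\res Z_l]$. Choose $m\ge l$ such that all sets of rank below this bound have codes over $Z_m$. The following sentence is then true:
\begin{quote}
for any choice of the constants in $\varphi$ and any $x'\in p[T^*\res Z_l]$, if $\psi(x')\in\Th_i$, then $\varphi(d)\in\Th_m$ for some code $d$ over $Z_m$.
\end{quote}
Applying $k$ pointwise to a branch shows that $x\in p[k(T^*\res Z_l)\res Z_l^y]$. So, by $(*)$, $\varphi(d)\in\Th_m^y$ for some $d$, as desired.

Every element of $\fM^*$ is definable from an ordinal and a set of reals. By minimizing the ordinal, we see that every existential sentence in $\Th^y$ is witnessed by a term. Thus the terms, modulo equality in $\Th^y$, form a model of $\Th^y$. This model is wellfounded. Indeed, since $\lambda=\omega_1^{V[G]}$, a descending sequence of terms in $V[G]$ would lie within one $\Th_i^y$, and it would belong to $N$.

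In the transitive collapse of the term model, the reals are $\R^*$, each constant $d$ denotes $B_d^y$, and the sets of reals are exactly the $B_d^y$, that is, the members of $\Gamma^*$. The collapse is therefore a level $L_{\eta}(\Gamma^*,\R^*)$. Like $\fM^*$, it satisfies $\mathsf{ZF}_0+{}$``$\Theta$ is singular'' and says that no earlier level does so. Hence it is $\fM^*$. This proves the claim.

\medskip
We can now finish the proof of the lemma. The following sentence is true:
\begin{quote}
for every $x\in p[T^*\res Z_0]$ there is a code $d$ over $Z_0$ such that ``$\dot f(x)<w(d)$'' is in $\Th_0$.
\end{quote}
To see this, let $(x,u)$ be a branch of $T^*\res Z_0$, say with $u(0)=\iota(\xi)$. In $V$, take a code $d_0$ such that $w(B_{d_0})$ exceeds all values of $f$ on the set attached to $\xi$ in clause (3). Then $k(d_0)$ is a code over $Z_0$, and it works for $x$ by elementarity.

The tree $T^*\res Z_0$ is the copy of $T$ under $\iota$. So its image under $k$ is the copy of $T^*$ under $k(\iota)$. By \eqref{bottom}, the restriction of this image to $Z_0^y$ has projection $p[T^*\res y]$. Let $x\in p[T^*\res y]$. By $(*)$ and Claim \ref{c5}, there is a code $d$ over $Z_0^y$ with $f^*(x)<w(B_d^y)$. If $e$ enumerates $y$, then $B_d^y$ is Wadge reducible to $W_e^*$, by \eqref{bottom} and Claim \ref{c1}(c). Hence $f^*(x)<w(W^*_e)$, as required.
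\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{dmt}, only the regularity of $\Theta$ is in question. Suppose that $\Theta$ is singular in the derived model, and take a witness $(c,f,T)$ there. The code $c$ lies in an extension of $V$ by a poset of size ${<}\lambda$. In that extension $\lambda$ is still a Woodin limit of Woodin cardinals, so we may assume that $c\in V$. By homogeneity, the same code and the same formulas define a witness in every derived model of $V$ at $\lambda$.

Let $G\subseteq\Q_{<\lambda}$ be generic, with ultrapower $j\colon V\to M$. If some condition forces $j(\Hom_{<\lambda})\neq\Hom^*$, take $G$ to contain it. Put $\Gamma=\Hom^*$, $D=L(\Gamma,\R^*)$ and $\theta=\Theta^D$, and let $(c,f,T)$ now denote the witness in $D$. We have
\[
M\models\text{``$\Gamma$ is $j(\lambda)$-stable.''}
\]
Indeed, if $\Gamma\neq j(\Hom_{<\lambda})$, the first case of stability holds by Fact \ref{tower}(4). Otherwise every condition forces equality, and the second case holds in $M$ by elementarity. Apply Lemma \ref{mainlemma} inside $M$, obtaining $\cG=\{h_n\mid n<\omega\}$.

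We claim that each $h\in\cG$ belongs to $V$. Since $|\theta|=\lambda$ in $V[G]$ and $\Q_{<\lambda}$ has size $\lambda$, there is a bijection $b\colon\lambda\to\theta$ in $V$. As $h$ is $c$-canonical in $M$, there is $F\colon\theta^{<\omega}\to\theta$ in $M$ such that the restriction of $h$ to any countable $F$-closed set $X$ is OD in $D$ from $X$ and $c$. Since $\lambda=\omega_1^{V[G]}$, the set $b[\alpha]$ is closed under $F$ and $h$ for club many $\alpha<\lambda$. For such $\alpha$, both $b[\alpha]$ and $c$ are in $V$, so the restriction of $h$ to $b[\alpha]$ is in $V$ by homogeneity. Thus $b$ and G\"odel pairing code $h$ by a subset of $\lambda$ all of whose proper initial segments are in $V$. By Lemma \ref{approx}, $h\in V$.

By presaturation, the sequence $\langle h_n\mid n<\omega\rangle$ is in $V(\R^*)$. It is also in $M$. For $x\in\R^*$, let $u_x$ be the leftmost branch of $T_x$, and let $y_x$ be the closure of $\mathrm{ran}(u_x)$ under the functions $h_n$. Let $e_x$ enumerate $y_x$ by listing, in a fixed order, the values of all terms built from the $h_n$ and the $u_x(m)$. The set
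\[
B=\{\langle x,z\rangle\mid z\in W_{e_x}\}
\]
belongs to both $M$ and $V(\R^*)$. By Lemma \ref{both}, $B\in\Gamma$. For every $x$ we have $x\in p[T\res y_x]$, so
\[
f(x)<w(W_{e_x})\le w(B)<\theta.
\]
This contradicts the cofinality of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inner}]
Let $A\in\Hom_{<\lambda}$, and let $j\colon V\to M$ be as in Fact \ref{tower}. By Theorem \ref{main} and Fact \ref{tower}(4), $\Hom^*$ shows in $M$ that the conclusion holds for $j(A)=A^*$ and $j(\lambda)$. By elementarity, it holds in $V$ for $A$ and $\lambda$.
\end{proof}

\end{document}
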